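# Glauber dynamics samples colorings of G(n, d/n) up to the shattering threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be large and $d\le q(\log q-20\log\log q)$. We prove that, with high probability, the single-site Glauber dynamics for proper $q$-colorings of $G(n,d/n)$ mixes in time $n^{2+o_q(1)}$ from every initial coloring. So $(1+o(1))d/\log d$ colors suffice, whereas previous bounds needed more than $d$. The range is optimal to first order.

## 1. Introduction

The Glauber dynamics, or Gibbs sampler, picks a uniformly random vertex and gives it a uniformly random color absent from its neighborhood. Mossel and Sly [MS] proved that it mixes in polynomial time on $G(n,d/n)$ once $q$ exceeds a constant depending on $d$. They asked for the critical number of colors, and whether rapid mixing extends beyond the tree uniqueness threshold $q\approx d$.

**Previous results.** Efthymiou [E] reduced the requirement to $q=O(d)$, and Efthymiou, Hayes, Štefankovič and Vigoda [EHSV] to $q\ge(1.7632\ldots+o(1))d$. The best bounds are $q\ge(1+o(1))d$, by Li and Yang [LY], and $q\ge d+d^{1/2+\varepsilon}$, by Schiller [S], whose mixing time is $n^{2+o_d(1)}$. Both stop at uniqueness.

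For $q\ge(1+o(1))d/\log d$, the dynamics was known to mix rapidly on regular trees [SZ] and to be irreducible on the random graph [AF]. Galanis and Zhang [GZ] recently gave a different algorithm, based on edge insertion and rejection, which samples with error $n^{-\omega(1)}$ for $q\ge d/\log d$. Their range is slightly larger than ours in the second-order term, but their method does not bound the mixing time of the dynamics.

**Theorem 1.** There is an absolute constant $q_0$ with the following property. Fix $q\ge q_0$ and
$$0<d\le q(\log q-20\log\log q),$$
and put $\zeta=(\log q)^{-7}$. With probability tending to one over $G\sim G(n,d/n)$, the Glauber dynamics on proper $q$-colorings of $G$ is irreducible and has spectral gap at least $n^{-1-\zeta}$. For all $\varepsilon\in(0,1)$, its mixing time from the worst initial coloring satisfies
$$t_{\rm mix}(\varepsilon)\le n^{1+\zeta}\bigl(n+\log(1/\varepsilon)\bigr).$$
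The same holds for the uniform random graph with $\lfloor dn/2\rfloor$ edges.

In particular, the theorem applies to all $q\ge(1+\delta)d/\log d$ once $d\ge d_0(\delta)$.

For the random graph with $dn/2$ edges, Achlioptas and Coja-Oghlan [AC, Theorem 1] proved that the colorings shatter when $(1+o_q(1))q\log q\le d\le(2-o_q(1))q\log q$. That is, they split into exponentially many regions at linear Hamming distance from one another, so the dynamics is not irreducible. Together with Theorem 1, this answers the question of Mossel and Sly to first order: **rapid mixing first fails at $q=(1+o(1))d/\log d$.**

**Method.** We start from a Bochner identity, following [BCDP, G+, CL] and, in the form used here, Haqi [H] and Schiller [S]. Least eigenvalues were used to pass the uniqueness threshold for the hard-core model in [CCCYZ]. For colorings with $q<d$, the pointwise bounds behind these arguments fail, because a vertex and a deep tree around it can be frozen. There are two new steps.

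1. We keep the second-derivative terms of the Bochner identity. Two Hardy-type inequalities show that they pay for the bad configurations. This gives a spectral gap when the vertices of large degree are pinned (Sections 4 and 5).
2. We prove this gap for all 1-forms, rather than only for gradients. It can then be localized in space, which lets us release the pinned vertices scale by scale (Sections 6 and 7).

We also adapt the local uniformity computation of Dyer and Frieze [DF], the passage from discrepancy to eigenvalues of Bilu and Linial [BL], IMS localization [CFKS], and the moat-growing argument of Goemans and Williamson [GW].

**Conventions.** Put
$$\Lambda=\log q,\qquad L=\Lambda^{14},\qquad D=q(\Lambda-20\log\Lambda+1),\qquad p=d/n.$$
Thus $d+q\le D\le q\Lambda$. Constants in $O(\cdot)$ are absolute. We take $q$ large, and then $n$ large. The graph $G$ has vertex set $V$ and adjacency matrix $A$. We write $N(v)$ for the neighborhood of $v$, and $e(S,T)=1_S^\top A1_T$.

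We use the Chernoff and Bernstein inequalities and three standard facts.

* **Finner's inequality** [F]. If $Y_i\ge0$ are functions of independent variables, and each variable is used by at most two of them, then $\mathbb E\prod Y_i\le\prod(\mathbb EY_i^2)^{1/2}$.
* **Empty bins** [DR]. If balls are thrown independently, with arbitrary distributions, the number $Y$ of empty bins satisfies $\Pr(Y\le\mathbb EY/2)\le e^{-\mathbb EY/8}$.
* **Recoloring** [DFFV]. The proper $q$-colorings of a $k$-degenerate graph are connected under single-vertex recolorings if $q\ge k+2$.

## 2. The random graph

**Lemma 2.** With high probability the following hold.

* **(G1)** For all $S,T\subseteq V$, $\ \bigl|e(S,T)-p|S||T|\bigr|\le\Lambda^{-7}p|S||T|+\Lambda^9(|S|+|T|)$.
* **(G2)** Under every partial map from $V$ to $[q]$, at most $n/\Lambda^3$ vertices have fewer than $2\Lambda^{17}$ colors missing from their neighborhoods.
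* **(G3)** Every connected $T\subseteq V$ satisfies $\sum_{x\in T:\deg x>D}\deg x\le\Lambda^4(|T|+\log n)$.
* **(G4)** All degrees are at most $\log n$. At most $\log\log n$ vertices lie on cycles of length at most 4. Every set of $s\le\log^3n$ vertices spans at most $3s/2$ edges.

*Proof.* (G4) consists of standard first-moment bounds.

(G1). There are at most $(2en/s)^s$ pairs with $|S|+|T|=s$. Put $\mu=p|S||T|$. The variable $e(S,T)$ is a sum of independent terms in $[0,2]$ and has variance at most $2\mu$. A violation requires a deviation of at least $\Lambda^{-7}\mu+\Lambda^9s/2$ from its mean. By Bernstein's inequality this has probability at most $2e^{-\Lambda^2s/12}$, which suffices for a union bound over $s\ge n/q^4$.

For smaller $s$ we have $\mu\le s$, so a violation requires $S\cup T$ to span at least $\Lambda^9s/2$ edges. This has probability at most $(ds/n)^{\Lambda^9s/2}\le(s/n)^{\Lambda^9s/4}$, which again suffices.

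(G2). Fix the partial map. At a given vertex, different colors are missing independently. By convexity, the expected number missing is at least $q(1-p)^{n/q}\ge\Lambda^{20}/2$. So the vertex misses fewer than $2\Lambda^{17}$ colors with probability at most $e^{-\Lambda^{20}/16}$. By Finner's inequality, this happens at all of $\lceil n/\Lambda^3\rceil$ given vertices with probability at most $e^{-n\Lambda^{17}/32}$. There are at most $(2q+2)^n$ choices of the map and the vertices.

(G3). The expected number of $t$-vertex subtrees is at most $n(eD)^t$. Condition on the presence of one such tree. Let $Y_x$ count the non-tree edges at its vertex $x$, and put $Z_x=Y_x1\{Y_x>D-q/2\}$. If $\deg x>D$ and $Z_x=0$, then the tree degree of $x$ exceeds $q/2\ge Y_x/(2\Lambda)$. Hence the sum in (G3) is at most $6\Lambda t+\sum Z_x$.

With $a=1/(4\Lambda)$ we have $\mathbb Ee^{aY_x}\le e^{(D-q)(a+a^2)}$, so
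$$\mathbb Ee^{a^2Z_x}\le1+e^{-(a-a^2)(D-q/2)}\,\mathbb Ee^{aY_x}\le1+e^{-aq/2+2a^2D}\le2.$$
Finner's inequality gives $\mathbb E\exp(\tfrac12a^2\sum Z_x)\le2^t$. Thus $\sum Z_x>\frac12\Lambda^4(t+\log n)$ has probability at most $2^te^{-\Lambda^2(t+\log n)/64}$. Sum over trees and over $t$. ∎

Properties (G1)–(G3) fail with probability $O(1/n)$. They therefore survive conditioning on $\lfloor dn/2\rfloor$ edges, an event of probability $\Theta_d(n^{-1/2})$. Property (G4) is equally standard in that model. From now on $G$ is any graph satisfying (G1)–(G4).

Let $H_0$ consist of the vertices that have degree greater than $D$ or lie on a cycle of length at most 4. Starting from $H_0$, repeatedly add a vertex with at least two neighbors in the current set. Call the final set $H$. The components of $G[H]$ are the **defects**, and $V\setminus H$ is the **bulk**.

The bulk induces a graph of girth at least 5. Each bulk vertex has degree at most $D$ and at most one neighbor in $H$. The **mass** of a defect $X$ is
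$$m(X)=L^{-1}\sum_{x\in X}\max(\deg x,D)\ \ge\ \Lambda|X|.$$

**Lemma 3.** Every defect has at most $\log n$ vertices. The defects contained in a connected set $T$ have total mass at most $\Lambda^{-9}(|T|+\log n)$.

*Proof.* Let $X$ be a component of the current set during the construction, and let $h=|X\cap H_0|$. By (G3) and (G4),
$$h\le\log\log n+\Lambda^4(|X|+\log n)/D.$$
So $|X|\le4h$ implies $|X|\le\log n$. Initially $|X|=h$. If all components have size at most $\log n$, the next addition creates a component $X$ of size at most $1+\log^2n$. It spans at least $2(|X|-h)$ edges, so (G4) gives $|X|\le4h$. By induction, both bounds hold throughout.

Added vertices contribute the minimum possible mass $D/L$. The mass in $T$ is therefore at most $4L^{-1}\bigl(D\log\log n+\Lambda^4(|T|+\log n)\bigr)$. ∎

Let $\Omega_X$ be the set of proper $q$-colorings of $G[X]$. By (G4), $G[X]$ is 3-degenerate. So $\Omega_X$ is nonempty and connected under single-vertex recolorings. Also $|\Omega_X|\le e^{m(X)}$.

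## 3. Forms and the Bochner identity

A **system** consists of finitely many sites, each with a finite set of states, and constraints on pairs of adjacent sites. Let $\Omega$ be its set of valid configurations. A **move** is a pair of configurations differing at exactly one site. Write $\ell_i(\sigma)$ for the number of states available at site $i$ given the rest of $\sigma$, including the current state.

There are two kinds of **faces**. A triangle consists of three configurations that differ only at one site. A square consists of four configurations obtained by choosing between two states at each of two sites.

A **form** is an antisymmetric function $g(\sigma,\sigma')$ on oriented moves. All norms are unnormalized $\ell^2$ norms, counting each configuration, move or face once. Put $\nabla f(\sigma,\sigma')=f(\sigma')-f(\sigma)$, with adjoint $\nabla^*g(\sigma)=-\sum_{\sigma'}g(\sigma,\sigma')$. Let $\operatorname{curl}g$ be the sum of $g$ around each face, so that $\operatorname{curl}\nabla f=0$. Define
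$$\mathcal E(f)=\|\nabla f\|^2,\qquad Q(g)=\|\nabla^*g\|^2+\|\operatorname{curl}g\|^2.$$
We write $\mathcal E_W$ for the part of $\mathcal E$ coming from moves at sites in $W$. We write $Q\ge\lambda$ if $Q(g)\ge\lambda\|g\|^2$ for all forms $g$.

Suppose $Q\ge\lambda>0$. Applying this to gradients of eigenfunctions shows that every nonzero eigenvalue of $\nabla^*\nabla$ is at least $\lambda$. Orthogonal projection onto gradients then decomposes every form as
$$g=\nabla u+g',\qquad\|u\|\le\lambda^{-1/2}\|g\|,\qquad\|g'\|\le\lambda^{-1/2}\|\operatorname{curl}g\|.\tag{1}$$
If $\Omega$ is also connected by moves, and $\bar f$ is the mean of $f$, then
$$\|f-\bar f\|^2\le\lambda^{-1}\mathcal E(f).\tag{2}$$

Let $g_i$ be the part of $g$ supported on moves at site $i$, and let $Q(\cdot,\cdot)$ be the bilinear form of $Q$.

**Lemma 4.** We have
$$Q(g_i)=\sum_{\text{moves at }i}\ell_i\,g^2+\sum_{\text{squares}}(\operatorname{curl}g_i)^2.$$
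For $i\ne j$, $Q(g_i,g_j)$ is the sum of $g(\sigma,\sigma')g(\sigma,\sigma'')$ over all $\sigma$ and all moves $\sigma\to\sigma'$ at $i$ and $\sigma\to\sigma''$ at $j$ that cannot be made simultaneously. In particular, it vanishes for nonadjacent sites.

*Proof.* Fix all sites except $i$. The moves at $i$ form a complete graph on $\ell_i$ vertices, on which
$$\sum_a\Bigl(\sum_bg_{ab}\Bigr)^2+\sum_{a<b<c}(g_{ab}+g_{bc}+g_{ca})^2=\ell_i\sum_{a<b}g_{ab}^2,$$
because the cross terms cancel. This gives the first formula.

Next, $\langle\nabla^*g_i,\nabla^*g_j\rangle$ is the stated sum without the restriction on the two moves. A pair of moves that can be made simultaneously is a corner of a unique square. Let $\alpha_0,\alpha_1$ be the values of $g$ on the parallel $i$-moves of a square, and $\beta_0,\beta_1$ those on its parallel $j$-moves. Its four corners contribute $(\alpha_0-\alpha_1)(\beta_0-\beta_1)$. This cancels $\operatorname{curl}g_i\cdot\operatorname{curl}g_j=(\alpha_0-\alpha_1)(\beta_1-\beta_0)$. ∎

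When the site $v$ is a single vertex of a coloring, put $x_v=x_v(\sigma,c)=g(\sigma,\sigma^{v\to c})$ if recoloring $v$ with $c$ is a move, and $x_v=0$ otherwise. Moves at adjacent vertices $u,v$ conflict exactly when they use the same new color. Hence
$$Q(g_u,g_v)=\sum_{\sigma,c}x_ux_v,\qquad|Q(g_u,g_v)|\le2\|g_u\|\|g_v\|.\tag{3}$$

## 4. A Hardy inequality for vertices with few colors

A **bulk system of deficiency $r$** consists of the proper list colorings of $G[U]$, where $U$ is a subset of the bulk and each list contains at least $q-r$ of the $q$ colors.

A bulk vertex $w$, whether or not it lies in $U$, is **poor** in $\sigma$ if fewer than $2\Lambda^{17}$ colors of $[q]$ are missing from $N(w)\cap U$. If $r\le5$ and $w\in U$ is not poor, then $\ell_w\ge\Lambda^{17}$.

**Lemma 5.** In a bulk system of deficiency 5, for every bulk vertex $v$ and every $h:\Omega\to\mathbb R$,
$$\sum_{\sigma:\ v\text{ poor}}h(\sigma)^2\le L^{-1}\mathcal E(h)+q^{-10}\|h\|^2.$$

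The lemma does not assume that $\Omega$ is connected.

*Proof.* Take neighborhoods and distances in $G[U\cup\{v\}]$. Call a vertex **blocked** if it has more than $q/\Lambda$ poor neighbors.

*Local step.* Fix $w$, and fix the colors outside $N(w)$. There are no triangles, so this determines which neighbors of $w$ are poor and which colors are available to each neighbor. Suppose $w$ is not blocked, and fix also the colors of its poor neighbors. They leave a set $R$ of at least $q(1-1/\Lambda)$ colors unused.

Under the uniform measure, the other neighbors $u\in U$ choose colors independently from sets of size $\ell_u\ge\Lambda^{17}$. By the AM–GM inequality, the expected number of colors missing at $w$ is at least
$$|R|\prod_u(1-1/\ell_u)^{\ell_u/|R|}\ \ge\ |R|\,e^{-(1+2\Lambda^{-17})D/|R|}\ \ge\ \tfrac q2e^{-D/q-2}\ \ge\ \Lambda^{19}.$$
By the empty-bins bound, $w$ is poor with probability at most $q^{-20}$.

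The configurations just considered form a product of complete graphs, whose Laplacian has gap at least $\Lambda^{17}$. On each such product use $h^2\le2(h-\bar h)^2+2\bar h^2$. For every event $E$ that does not depend on the colors in $N(w)$, we obtain
$$\sum_{\sigma\in E:\ w\text{ poor, not blocked}}h^2\le2\Lambda^{-17}\mathcal E_{N(w)}(h)+2q^{-20}\sum_{\sigma\in E}h^2.\tag{4}$$

*Global step.* Let $C=C(\sigma)$ be the component of $v$ in the subgraph induced by the poor vertices, with $C=\emptyset$ if $v$ is not poor. By (G2), $|C|\le n/\Lambda^3$. By (G1),
$$e(C,C)\le(2d/\Lambda^3+2\Lambda^9)|C|\le\frac q{2\Lambda}|C|.$$
So at least half the vertices of $C$ are not blocked.

If $\operatorname{dist}(v,w)\le2$, let $E_w=\Omega$. Otherwise, let $E_w$ be the event that some path of poor vertices, all at distance at least 3 from $w$, joins $v$ to a vertex at distance exactly 3 from $w$. Then:

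* $E_w$ does not depend on the colors in $N(w)$;
* $E_w$ holds whenever $w\in C$;
* if $E_w$ holds, then $w$ is within distance 3 of $C\cup\{v\}$, so $E_w$ holds for at most $2D^3(1+|C|)$ vertices $w$.

Summing (4) over $w$, with $E=E_w$, gives
$$\sum_\sigma h^2|C|\le4D\Lambda^{-17}\mathcal E(h)+8D^3q^{-20}\sum_\sigma h^2(1+|C|).$$
Therefore $\sum h^2|C|\le8D\Lambda^{-17}\mathcal E(h)+q^{-13}\|h\|^2$.

If $v$ is poor and blocked, then $|C|\ge q/\Lambda$. Combining this with (4) for $w=v$ yields
$$\sum_{v\text{ poor}}h^2\le(2+8\Lambda^2)\Lambda^{-17}\mathcal E(h)+q^{-10}\|h\|^2.\qquad∎$$

## 5. The spectral gap in the bulk

We first prove a matrix inequality. Let $S\subseteq V$ carry numbers $\ell_v^*\in[L,q]$. Put
$$\|x\|_*^2=\sum_{v\in S}\ell^*_vx_v^2,\qquad S_j=\{v\in S:2^j\le\ell_v^*<2^{j+1}\},\qquad n_j(v)=|N(v)\cap S_j|.$$
Only indices with $L/2<2^j\le q$ occur, and there are at most $2\Lambda$ of them. For $v\in S$, call $(v,j)$ **crowded** if $n_j(v)>\Lambda^22^j$.

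**Lemma 6.** One can delete edges of $G[S]$, each joining $v$ to $S_j$ for some crowded pair $(v,j)$, so that the remaining adjacency matrix $A'$ satisfies, for all $x\in\mathbb R^S$,
$$x^\top A'x\ge-O(\Lambda^{-1/2})\|x\|_*^2,\qquad|x|^\top A'|x|\le O(\Lambda^3)\|x\|_*^2.$$

*Proof.* Call a nonempty class $S_j$ small if $p|S_j|\le4\Lambda^22^j$, and large otherwise. Let $S'$ be the union of the small classes. Delete all edges from $v$ to $S_j$ in either of two cases:

* $S_j$ is small and $n_j(v)>7\Lambda^22^j$;
* $S_j$ is large and $n_j(v)>\Lambda^22^j$.

Put $w_v=1/\ell_v^*$, and write $w(\cdot)$ for the total weight of a set. Then
$$\sum_uA'_{vu}w_u\le14\Lambda^3,\qquad p\,w(S')\le8\Lambda^3.\tag{5}$$
The second assertion follows from $2|x_ux_v|\le x_v^2w_u/w_v+x_u^2w_v/w_u$.

Let $Y_j^\pm$ be the set of $v\in S$ with $\pm(n_j(v)-p|S_j|)>p|S_j|/2+\Lambda^22^j$. Applying (G1) to $(Y_j^\pm,S_j)$, and using $\Lambda^22^j\ge\Lambda^9$, gives $p|Y_j^\pm|\le4\Lambda^9$. The union $Y$ of all these sets therefore has $p\,w(Y)\le16\Lambda^{-4}$. An edge of $G[S]$ with no endpoint in $Y$ survives exactly when both endpoints lie in $S'$.

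Let $J$ be the all-ones matrix. Suppose $y,z$ have entries in $[-1/L,1/L]$. Splitting them by sign and integrating (G1) over level sets gives
$$|y^\top(A-pJ)z|\le\Lambda^{-7}p\|y\|_1\|z\|_1+2\Lambda^{-5}(\|y\|_1+\|z\|_1).\tag{6}$$

Put $R=A'-p1_{S'}1_{S'}^\top$. Since $x^\top A'x\ge x^\top Rx$, it suffices to bound $|x^\top Rx|$. For $t>0$ define
$$y^t_v=w_v\operatorname{sgn}(x_v)1\{|x_v|>tw_v\},\qquad\nu(t)=\|y^t\|_1.$$
Then $x=\int_0^\infty y^t\,dt$ and $\|x\|_*^2=\int_0^\infty2t\,\nu(t)\,dt$. For $s\le t$ we claim
$$|(y^s)^\top Ry^t|\le\min\bigl\{O(\Lambda^3)\nu(t),\ O(\Lambda^{-4})\nu(s)\bigr\}.$$

The first bound follows from (5). For the second, write $R$ as the restriction of $A-pJ$ to $S'$, plus a matrix with entries in $\{0,\pm1\}$ supported on edges meeting $Y$. By (5) and (6), the first part contributes $O(\Lambda^{-4})\nu(s)$. The second part contributes at most $2(|y^s|1_Y)^\top A|y^s|$, which by (6) is at most $(4p\,w(Y)+8\Lambda^{-5})\nu(s)$. This proves the claim.

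Now integrate over $s\le t$, using the first bound when $t>\Lambda^{7/2}s$ and the second otherwise. Each region contributes $O(\Lambda^{-1/2})\|x\|_*^2$. ∎

**Proposition 7.** In a bulk system of deficiency 3, let $g$ be a form and put $\mathcal N_v=Q(g_v)$. Then
$$Q(g)\ge\tfrac12\sum_v\mathcal N_v\ge\|g\|^2,\qquad\sum_{u\ne v}|Q(g_u,g_v)|\le\Lambda^4\sum_v\mathcal N_v.\tag{7}$$
Moreover, $\Omega$ is nonempty and connected.

*Proof.* Let $a,c$ be distinct colors in the list of $v$. The moves between $a$ and $c$ at $v$ are indexed by the colorings $\tau$ of $U\setminus\{v\}$ that avoid $a,c$ on $N(v)$. These form a bulk system of deficiency 5. Let $h_{v,ac}$ be $g$ viewed as a function on that system. By Lemma 4,
$$\mathcal N_v=\sum_{\{a,c\}}\Bigl(\sum_\tau\ell_v\,h_{v,ac}(\tau)^2+\mathcal E(h_{v,ac})\Bigr)\ge2\|g_v\|^2.\tag{8}$$

For each pair $(\sigma,c)$ we apply Lemma 6, with $S$ the set of vertices that can move to color $c$, and with $\ell_v^*=\max(\ell_v(\sigma),L)$.

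*Step 1: short lists.* We have $\ell_v^*\le\ell_v+L\,1\{v\text{ poor}\}$. Apply Lemma 5 to each $h_{v,ac}$. Each move has two orientations, so (8) gives
$$\sum_{\sigma,c}\ell_v^*x_v^2\le4\mathcal N_v.\tag{9}$$

*Step 2: crowded pairs.* Let $\Phi_u(\sigma,c)$ be the sum of $n_j(v)$ over crowded pairs $(v,j)$ with $v\in N(u)\cap S$. We claim
$$\sum_{\sigma,c}\Phi_ux_u^2\le16\Lambda\,\mathcal N_u.\tag{10}$$

Fix $u$, its current color $a$ and its new color $c$, and put $h=h_{u,ac}$. Fix $v\in N(u)\cap U$ and $j$. The set $W=(N(v)\cap U)\setminus\{u\}$ is independent and contains no neighbor of $u$. Fix the colors outside $W$. They determine
$$W'=\{w\in W:\ c\text{ is available at }w,\ \ 2^j\le\ell_w^*<2^{j+1}\}.$$
Put $k=|W'|+1$. If $v\in S$, then no vertex of $W$ has color $c$, and $n_j(v)\le k$. We may therefore assume $k>\Lambda^22^j$.

Among the configurations with these fixed colors, let level $i$ consist of those in which exactly $i$ vertices of $W'$ have color $c$. Let $b_i$ be the sum of $h^2$ on level $i$. Let $\mathcal E_i$ be the energy of the moves between levels $i$ and $i+1$. The pair $(v,j)$ contributes at most $kb_0$ to $\sum\Phi_uh^2$.

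A configuration on level $i$ has $k-1-i$ moves to level $i+1$. A configuration on level $i+1$ has at most $(i+1)2^{j+1}$ moves to level $i$. Summing $h(\tau)^2\le2(h(\tau)-h(\tau'))^2+2h(\tau')^2$ over these moves gives
$$(k-1-i)b_i\le2\mathcal E_i+4(i+1)2^jb_{i+1}.$$
For $i+1\le\Lambda^2/32$, this implies $kb_i\le4\mathcal E_i+kb_{i+1}/4$. Iterate, and then sum over the colors outside $W$. The total contribution of $(v,j)$ is at most
$$4\mathcal E_W(h)+D\,4^{-\lfloor\Lambda^2/32\rfloor}\|h\|^2.$$

There are no 4-cycles, so the sets $W$ for different $v$ are disjoint. Summing over $v$ and $j$ gives at most $8\Lambda(\mathcal E(h)+\|h\|^2)$. Summing over ordered pairs $(a,c)$ proves (10).

*Step 3: the cross terms.* By (3), $\sum_{u\ne v}Q(g_u,g_v)=\sum_{\sigma,c}x^\top Ax$. On a deleted edge from $v$ to $u\in S_j$, with $(v,j)$ crowded, use
$$2|x_ux_v|\le\frac{\Lambda^2}{n_j(v)}x_v^2+\frac{n_j(v)}{\Lambda^2}x_u^2.$$
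The deleted edges contribute at most $2\Lambda^3\sum_vx_v^2+\Lambda^{-2}\sum_u\Phi_ux_u^2$ in absolute value. By (9) and (10), this sums over $(\sigma,c)$ to $O(1/\Lambda)\sum\mathcal N_v$.

For the surviving edges use Lemma 6 and (9). Altogether,
$$\sum_{u\ne v}Q(g_u,g_v)\ge-O(\Lambda^{-1/2})\sum_v\mathcal N_v,\qquad\sum_{u\ne v}|Q(g_u,g_v)|\le O(\Lambda^3)\sum_v\mathcal N_v.$$
This proves (7).

*Step 4: connectivity.* We use induction on $|U|$, the empty set being trivial. Let $\Omega'$ be the set of colorings of $U\setminus\{v\}$. It is nonempty and connected by induction, so it satisfies (2) with $\lambda=1$. Lemma 5 with $h=1$ shows that some element of $\Omega'$ extends to $v$. So $\Omega$ is nonempty.

Let $K$ be a component of $\Omega$, and let $K'$ be its projection to $\Omega'$. Distinct components have disjoint projections. Since $\mathcal E(1_K)=0$, Lemma 5 shows that $v$ is poor in at most $q^{-10}|K|\le q^{-9}|K'|$ elements of $K$.

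A move can leave $K'$ only by giving a neighbor of $v$ the sole color available at $v$. So at most $Dq^{-9}|K'|$ moves leave $K'$. Applying (2) to $1_{K'}$ gives $1-|K'|/|\Omega'|\le Dq^{-9}<1/2$. Hence there is only one component. ∎

We record one more consequence of Lemma 5 with $h=1$. In a bulk system of deficiency 3, a vertex takes one of three specified colors with probability at most $3\Lambda^{-17}+q^{-10}$. Therefore:

**(W)** Deleting up to three colors from a full list multiplies the number of colorings by at least $e^{-1/L}$.

## 6. Releasing one packet of defects

Let $\mathcal S$ be a set of defects, called **released**. The other defects are **pinned**. An **$\mathcal S$-system** is defined as follows.

* Its sites are the bulk vertices and the defects in $\mathcal S$.
* A defect $X\in\mathcal S$ is a single site, with state set $\Omega_X$.
* Bulk vertices have full lists, except that up to three colors may be deleted at each neighbor of a pinned defect.
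* Adjacent vertices must receive different colors.

Let $\mathcal P\subseteq\mathcal S$. Fixing the states of $\mathcal P$ gives an $(\mathcal S\setminus\mathcal P)$-system, which we call a fiber. So does requiring compatibility with up to three states of each defect in $\mathcal P$, because a bulk vertex has at most one neighbor in $H$.

Every $\mathcal S$-system is nonempty and connected. Indeed, by Proposition 7 the fibers over all of $\mathcal S$ are nonempty and connected, and two fibers that differ at one defect share a bulk coloring.

If a form $g$ vanishes on moves at $\mathcal P$, then discarding the faces not contained in a fiber gives
$$Q(g)\ge\sum_{\text{fibers over }\mathcal P}Q(g|_{\rm fiber}).\tag{11}$$

For a bulk vertex $v$, define $\mathcal N_v(g)$ as the sum of $Q(g_v|_{\rm fiber})$ over the fibers obtained by fixing all of $\mathcal S$. It is additive over the fibers of any $\mathcal P\subseteq\mathcal S$. By (3) and (7),
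$$\sum_{u\ne v\text{ in the bulk}}|Q(g_u,g_v)|\le\Lambda^4\sum_v\mathcal N_v(g).\tag{12}$$

**Lemma 8.** Suppose every $\mathcal S$-system has $Q\ge\lambda$, where $0<\lambda\le1$. Let $\mathcal P$ be a set of further defects of total mass at most $M$, where $M\ge\Lambda$. Then every $(\mathcal S\cup\mathcal P)$-system has $Q\ge\lambda^2e^{-4M}$.

*Proof.* Call the system whose only sites are those of $\mathcal P$ the **base**. It has at most $e^M$ configurations. Defects are nonadjacent, so Lemma 4 gives $Q\ge1$ on the base.

For a configuration, move or face $\gamma$ of the base, let $\Omega_\gamma$ be the set of configurations of the other sites that are compatible with all of $\gamma$. This is an $\mathcal S$-system. Let $Z$ be the number of configurations when $\mathcal P$ is deleted. The defects in $\mathcal P$ have at most $LM$ bulk neighbors. Applying (W) for each choice of states of $\mathcal S$ gives
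$$e^{-M}Z\le|\Omega_\gamma|\le Z.\tag{13}$$

Call moves at $\mathcal P$ horizontal, and the other moves vertical. Faces are then vertical, mixed or horizontal. Write $\operatorname{curl}_m$ and $\operatorname{curl}_h$ for the curl on the last two kinds. Put $b=2e^{M/2}$ and $\mu=\lambda^{-1/2}$.

The horizontal gradient, $\operatorname{curl}_m$ on vertical forms, and $\operatorname{curl}_h$ all have operator norm at most $b$. Indeed, their matrices have entries in $\{0,\pm1\}$, with at most 4 nonzero entries per row and $e^M$ per column.

Let $g$ be a form, and put $\delta=Q(g)^{1/2}$.

*Vertical part.* Apply (1) to the vertical part of $g$ in each fiber. This gives $g=\nabla u+\alpha+\beta$, with $\alpha$ vertical, $\beta$ horizontal, and
$$\|u\|\le\mu\|g\|,\qquad\|\alpha\|\le\mu\delta,\qquad\|\beta\|\le2b\mu\|g\|.$$
Since $\operatorname{curl}(\alpha+\beta)=\operatorname{curl}g$, we have $\|\operatorname{curl}_m\beta\|\le2b\mu\delta$ and $\|\operatorname{curl}_h\beta\|\le\delta$.

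*Horizontal part.* Over an oriented base move $\gamma$, the form $\beta$ is a function on $\Omega_\gamma$, and $\operatorname{curl}_m\beta$ is its gradient up to sign. Let $\omega$ be the form obtained by averaging $\beta$ over each $\Omega_\gamma$. By (2),
$$\|\beta-\omega\|\le2b\mu^2\delta,\qquad\|\omega\|\le2b\mu\|g\|,\qquad\|\operatorname{curl}_h\omega\|\le3b^2\mu^2\delta.$$

*Base.* The form $\omega$ is the lift of a form on the base. Apply (1) there and lift the result. By (13), this gives $\omega=\nabla u'+\omega'$ with
$$\|u'\|\le b\|\omega\|\le2b^2\mu\|g\|,\qquad\|\omega'\|\le b\|\operatorname{curl}_h\omega\|\le3b^3\mu^2\delta.$$

Combining the three decompositions,
$$\|g\|^2=\langle\nabla^*g,u+u'\rangle+\langle g,\alpha+(\beta-\omega)+\omega'\rangle\le9b^3\mu^2\delta\|g\|.$$
Thus $Q(g)\ge\lambda^2e^{-3M}\|g\|^2/5184\ge\lambda^2e^{-4M}\|g\|^2$. ∎

## 7. Releasing all defects

The total mass of the defects is linear in $n$, so Lemma 8 alone is not enough. We release many well-separated packets at once and pay for only one of them.

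### The schedule

Put
$$M_k=10^k\Lambda,\qquad t_k=\lceil5\Lambda^3M_k\rceil+2,\qquad s_0=1,\qquad s_k=s_{k-1}+t_k.$$

We maintain a partition of $V$ into connected **clusters**. At time 1 all defects are pinned. The clusters are then the sets $X\cup N(X)$, which are disjoint, and the remaining singletons. A cluster is **active** if it contains a pinned defect.

Stage $k\ge1$ takes place if some defect is still pinned, and runs from time $s_{k-1}$ to time $s_k$. In each of its $t_k$ steps, we merge clusters along all edges that have an endpoint in an active cluster. At the end of the stage, each active cluster releases a **packet**: an inclusion-maximal set of its pinned defects of total mass at most $M_k$. A packet may be empty.

**Lemma 9.** If stage $k$ takes place, then $M_k\le\Lambda^{-8}\log n$.

*Proof.* We charge the growth of clusters to defects. Initially, charge $|X|+2s_1$ to each defect $X$.

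Suppose a cluster remains active after stage $k$. By maximality, either its packet has mass greater than $M_k/2$, or it still has a pinned defect of mass greater than $M_k/2$. In the first case, divide a charge of $2t_{k+1}=O(\Lambda^3M_k)$ among the packet in proportion to mass. Otherwise, charge this amount to that pinned defect.

A defect $X$ is charged at most once as a member of a packet. Its charges of the second kind form a geometric series over stages with $M_k<2m(X)$. So its total charge is $O(\Lambda^3)m(X)$.

For a subgraph $T$, let $e(T)$ be its number of edges, and let $\operatorname{ch}(T)$ be the current total charge of the defects it contains. We claim the following at each time $s$ of stage $k$. Let $P$ be a list of $r$ vertices in a cluster $C$, with repetitions allowed.

* **(a)** If $C$ is active and $r\ge0$, some connected subgraph $T$ of $G[C]$ contains $P$ and all pinned defects of $C$, and satisfies $e(T)-\operatorname{ch}(T)\le rs-2s_k$.
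* **(b)** If $C$ is inactive and $r\ge2$, some connected subgraph $T$ of $G[C]$ contains $P$ and satisfies $e(T)-\operatorname{ch}(T)\le(r-2)s$.

Both hold at time 1, and (b) persists for an unchanged cluster. At the end of a stage, (a) becomes (b) for a cluster that turns inactive. For a cluster that stays active, the new charge lies in $T$, so it gives (a) with $s_{k+1}$ in place of $s_k$.

It remains to check a step from $s$ to $s+1\le s_k$. A new active cluster is a union of old clusters. Join these by a spanning tree of merging edges, and repeatedly remove inactive leaves that contain no point of $P$. Suppose $a\ge1$ active and $b$ inactive clusters remain.

Give each remaining cluster the list consisting of its points of $P$ and its endpoints of tree edges. These lists have total length $r+2(a+b-1)$. Each inactive cluster has a list of length at least 2, and each tree edge has at most one inactive endpoint. Hence $2b\le r+(a+b-1)$, which gives $a+b-1\le r+2a-2$.

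Join the subgraphs supplied by (a) and (b) using the tree edges. The resulting subgraph $T$ satisfies
$$\begin{aligned}e(T)-\operatorname{ch}(T)&\le(r+2a-2)s-2as_k+(a+b-1)\\&\le(r+2a-2)(s+1)-2as_k\\&\le r(s+1)-2s_k.\end{aligned}$$
This proves the claim.

Finally, apply (a) with $r=0$, and then Lemma 3:
$$e(T)+2s_k\le\operatorname{ch}(T)\le O(\Lambda^{-6})(e(T)+1+\log n).$$
Hence $s_k=O(\Lambda^{-6})\log n$. Since $M_k\le s_k/\Lambda^3$, the lemma follows. ∎

### Localization

Let $\mathcal S_k$ be the set of defects released by the end of stage $k$, with $\mathcal S_0=\emptyset$. Let $F_k$ be the set of vertices that have a neighbor in another cluster at time $s_k$. The sets $F_k$ decrease with $k$ and lie in the bulk.

**Proposition 10.** In every $\mathcal S_k$-system, every form $g$ satisfies
$$Q(g)\ge e^{-10M_k}\|g\|^2+\tfrac14\sum_{v\in F_k}\mathcal N_v(g).$$

The constant $1/4$ does not deteriorate with $k$. This term absorbs the localization error at the next stage.

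*Proof.* The case $k=0$ follows from (7). For $k\ge1$, put $M=M_k$, $t=t_k-1$ and $\kappa=\Lambda^{-3}$.

Contract the clusters present at the start of stage $k$. Let $\rho(i)\in[0,\infty]$ be the distance, in the contracted graph, from site $i$ to the nearest active cluster. After $t$ steps, every site with $\rho\le t$ lies in an active cluster. The last step puts all its neighbors in the same cluster. In particular,
$$F_k\subseteq F_{k-1}\cap\{\rho>t\}.\tag{14}$$

Set $\theta_i=0$ if $\rho(i)=0$, and $\theta_i=\frac\pi2\min\{1,e^{-\kappa(t-\rho(i))}\}$ otherwise. Put
$$g^{\rm out}=\sum_i(\sin\theta_i)g_i,\qquad g^{\rm in}=\sum_i(\cos\theta_i)g_i.$$
Then $\|g\|^2=\|g^{\rm out}\|^2+\|g^{\rm in}\|^2$, and by bilinearity
$$Q(g)=Q(g^{\rm out})+Q(g^{\rm in})+\sum_{i\ne j}\bigl(1-\cos(\theta_i-\theta_j)\bigr)Q(g_i,g_j).\tag{15}$$

*The outer part.* It vanishes on the defects released in stage $k$, since they have $\rho=0$. By (11) and induction,
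$$Q(g^{\rm out})\ge e^{-M}\|g^{\rm out}\|^2+\tfrac14\sum_{v\in F_{k-1}}\sin^2\theta_v\,\mathcal N_v(g).$$

*The inner part.* It is supported on sites with $\rho<t$. Split it according to the clusters at time $s_k$. Different pieces have nonadjacent supports, so they are $Q$-orthogonal by Lemma 4. Each piece vanishes on the stage-$k$ packets of all other clusters. Apply (11) to fix those packets, and then Lemma 8 with $\mathcal S=\mathcal S_{k-1}$ and $\lambda=e^{-M}$. This gives
$$Q(g^{\rm in})\ge e^{-6M}\|g^{\rm in}\|^2.$$

*The error.* A nonzero term of the last sum in (15) comes from adjacent sites with $\rho$-values $r$ and $r+1$, where $0\le r<t$. Both sites are bulk vertices in $F_{k-1}$.

If $r\ge1$, then $1-\cos(\theta_u-\theta_v)\le\kappa^2\theta_u\theta_v$. Apply (12) to the form $\sum\theta_vg_v$, summed over $v\in F_{k-1}$ with $\rho(v)\le t$. These terms have total absolute value at most
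$$\Lambda^{-2}\sum_{v\in F_{k-1},\,\rho(v)\le t}\theta_v^2\,\mathcal N_v(g)\ \le\ \tfrac14\sum_{v\in F_{k-1},\,\rho(v)\le t}\sin^2\theta_v\,\mathcal N_v(g).$$

If $r=0$, then $1-\cos(\theta_u-\theta_v)\le2e^{-2\kappa(t-1)}\le2e^{-10M}$. By (3), these terms total at most $4De^{-10M}\|g\|^2$.

Substituting in (15) and using (14),
$$Q(g)\ge(e^{-6M}-4De^{-10M})\|g\|^2+\tfrac14\sum_{v\in F_k}\mathcal N_v(g).$$
Since $e^{4M}\ge q^{40}\ge4D+1$, this completes the induction. ∎

## 8. Proof of Theorem 1

Put $M=\Lambda^{-8}\log n$. When all defects are released, the configurations are exactly the proper colorings of $G$. By Lemma 9 and Proposition 10, this system satisfies (2) with $\lambda=e^{-10M}$. It remains to replace moves of whole defects by moves of single vertices.

Let $f$ be a function on proper colorings. Let $\mathcal D(f)$ be the sum of $(f(\sigma)-f(\sigma'))^2$ over unordered pairs of colorings that differ at one vertex.

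For a proper coloring $\eta$ of $G[H]$, let $\Omega_\eta$ be the set of compatible bulk colorings. Let $F(\eta)$ be the mean of $f(\eta,\cdot)$ on $\Omega_\eta$, and put $\varphi_\eta=f(\eta,\cdot)-F(\eta)$. By Proposition 7,
$$\sum_\eta\|\varphi_\eta\|^2\le\mathcal D(f).\tag{16}$$

Put $Z_{\eta\eta'}=|\Omega_\eta\cap\Omega_{\eta'}|$. Regard $F$ as a function on colorings of $G$, and apply (2) to it:
$$\|F-\bar f\|^2\le e^{10M}\sum_{\{\eta,\eta'\}\text{ differing at one defect}}Z_{\eta\eta'}(F(\eta)-F(\eta'))^2.$$

Fix the defect $X$ and the colors on $H\setminus X$. By Lemma 3, $m(X)\le M$. So there are at most $e^{2M}$ pairs, and by (13) their weights are within a factor $e^M$ of each other. Each pair is joined by a simple path of at most $e^M$ single-vertex recolorings in $\Omega_X$. By Cauchy–Schwarz,
$$\|F-\bar f\|^2\le e^{14M}\sum_{\{\eta,\eta'\}\text{ differing at one vertex}}Z_{\eta\eta'}(F(\eta)-F(\eta'))^2.\tag{17}$$

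Suppose $\eta'$ is obtained from $\eta$ by recoloring $x$ with $c$. Put $I=\Omega_\eta\cap\Omega_{\eta'}$. Averaging $F(\eta)-F(\eta')=f(\eta,\cdot)-f(\eta',\cdot)-\varphi_\eta+\varphi_{\eta'}$ over $I$ gives
$$|I|(F(\eta)-F(\eta'))^2\le3\sum_{\tau\in I}(f(\eta,\tau)-f(\eta',\tau))^2+\frac{3\langle\varphi_\eta,1_I\rangle^2+3\langle\varphi_{\eta'},1_I\rangle^2}{|I|}.$$

The Laplacian on $\Omega_\eta$ has gap at least 1. So $\varphi_\eta=\nabla^*\psi_\eta$ for a form $\psi_\eta$ with $\|\psi_\eta\|\le\|\varphi_\eta\|$. A move in $\Omega_\eta$ leaves $I$ only by giving color $c$ to a neighbor of $x$, and there are at most $|I|\log n$ such moves. Therefore
$$\frac{\langle\varphi_\eta,1_I\rangle^2}{|I|}=\frac{\langle\psi_\eta,\nabla1_I\rangle^2}{|I|}\le\log n\sum_{u\in N(x)\setminus H}\|(\psi_\eta)_u\|^2.$$
Each bulk vertex has at most one neighbor in $H$. So the sum of this bound over $x$ and $c$ is at most $q\log n\,\|\varphi_\eta\|^2$.

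Combining this with (16) and (17),
$$\|f-\bar f\|^2=\sum_\eta\|\varphi_\eta\|^2+\|F-\bar f\|^2\le\bigl(1+3e^{14M}(1+q\log n)\bigr)\mathcal D(f).$$

The Glauber dynamics makes each single-vertex move with probability at least $1/(nq)$. Hence it is irreducible, and for large $n$ its relaxation time satisfies $t_{\rm rel}\le n^{1+15\Lambda^{-8}}$. Its transition matrix is an average of orthogonal projections, so it has no negative eigenvalues. The standard bound [LP, Chapter 12] now gives
$$t_{\rm mix}(\varepsilon)\le\bigl\lceil t_{\rm rel}\log(q^n/\varepsilon)\bigr\rceil\le n^{1+\Lambda^{-7}}\bigl(n+\log(1/\varepsilon)\bigr).\qquad∎$$
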